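# When does the derived category see the Hodge decomposition?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that derived equivalent smooth complex projective varieties of dimension $n$ have isomorphic rational Hodge structures in every degree, provided that $c_1^{n-2}\neq 0$ or that the Kodaira dimension is at least $n-2$. In particular they have the same Hodge numbers. The proof presents the equivalence as a family of equivalences between Calabi–Yau varieties and compares the $p$-adic volumes of the fibres. We also obtain equality of Hodge numbers when these fibres are abelian varieties of any dimension.

## Introduction

**0.1.** Let $X$ be a smooth complex projective variety of dimension $n$. The derived self-intersection of the diagonal in $X\times X$ is a linear fibration over $X$. This is the Hochschild–Kostant–Rosenberg theorem, the model case of the criterion of Arinkin and Căldăraru [AC]. On functions it gives
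$$HH_k(X)\cong\bigoplus_{p-q=k}H^q(X,\Omega_X^p).$$
The left side depends only on the derived category $D(X)$. The index $p$ records degree along the fibres, and derived equivalences do not respect it. This paper concerns the following question.

> *Does $D(X)$ nevertheless determine the individual summands?*

**0.2.** A conjecture attributed to Kontsevich predicts that derived equivalent varieties have the same Hodge numbers. Orlov's conjecture on motives [Or2] predicts that their rational Hodge structures are isomorphic. Our main result confirms both predictions for a large class of varieties in every dimension.

**Theorem 0.3.** *Let $X$ and $Y$ be derived equivalent smooth complex projective varieties of dimension $n\ge2$. Assume that $c_1(X)^{n-2}\ne0$ in rational cohomology, or that $K_X$ or $-K_X$ has Iitaka dimension at least $n-2$. Then for every $i$ there is an isomorphism of Hodge structures*
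$$H^i(X,\mathbb Q)\cong H^i(Y,\mathbb Q).$$
*In particular $h^{p,q}(X)=h^{p,q}(Y)$ for all $p,q$.*

**0.4.** The theorem follows from a more precise statement. We show that any equivalence $\Phi:D(X)\to D(Y)$ is, over dense open sets, a family of equivalences between varieties with torsion canonical bundle. Let $d$ be their dimension. We call the canonical cover of a general member the *Calabi–Yau fibre* of $\Phi$. Each hypothesis of Theorem 0.3 forces $d\le2$.

**Theorem 0.5.** *(a) If $d\le 2$, then $H^i(X,\mathbb Q)\cong H^i(Y,\mathbb Q)$ as Hodge structures for all $i$.*

*(b) If the Calabi–Yau fibre is an abelian variety, of any dimension, then $X$ and $Y$ have the same Hodge numbers.*

Nothing is assumed about degenerate fibres, and the fibration need not extend to a morphism on $X$. Part (a) applies, for example, to every relative equivalence between two families of surfaces, including K3-fibred Calabi–Yau varieties. We do not prove Kontsevich's conjecture in general: other Calabi–Yau fibres of dimension at least three remain open.

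**0.6.** Invariance of all Hodge numbers is known in dimension at most three [PS] and in dimension four [Ant, Ab1]. In arbitrary dimension it is known when $\pm K_X$ is big, where Kawamata [Kaw] shows that $X$ and $Y$ are K-equivalent. It is also known for hyperkähler varieties [Tae] and for direct factors of holomorphic symplectic varieties [Ab2].

Certain individual numbers are always invariant, among them $h^{1,0}$ [PS], $h^{2,0}$ [Ab2] and $h^{n-1,1}$ [Ab1]. The numbers $h^{0,q}$ are invariant for varieties of maximal Albanese dimension [CP]. Under the hypotheses of Theorem 0.3 the varieties $X$ and $Y$ need not be birational, so Kawamata's argument does not apply.

**0.7.** We count points by $p$-adic integration, following Batyrev [Bat] and Ito [Ito]. This reduces the problem to showing that corresponding fibres have equal volumes.

The difficult case is a pair of K3 surfaces $F,F'$, since the equivalence gives no correspondence between their points. We find instead one moduli space which parametrizes line bundles on curves both in $F$ and in $F'$. Integrating along its two Lagrangian fibrations shows that $\operatorname{Sym}^gF$ and $\operatorname{Sym}^gF'$ have equal volumes for a large $g$. A maximum principle over all finite extensions of the ground field then recovers the case $g=1$.

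**0.8.** Several ideas are borrowed. Section 1 builds on the use of supports by Kawamata [Kaw], Toda [Tod] and Lieblich–Olsson [LO2]. The use of Tate duality and Brauer classes in $p$-adic integrals is due to Groechenig, Wyss and Ziegler [GWZ]. Carocci, Orecchia and Wyss [COW] applied it to one-dimensional sheaves. The first step of Proposition 2.5 generalizes [PoS, Lemma 1], and (4.1) is a form of Denef's logarithmic Hensel lemma [Den]. Hassett and Tschinkel [HT] raised the question of comparing rational points of derived equivalent K3 surfaces.

**0.9.** Section 1 constructs the fibration. Section 2 reduces the problem to volumes and treats abelian fibres. Sections 3 and 4 treat K3 fibres. Section 5 passes from point counts to Hodge structures.

Throughout, $D(X)$ is the dg category of perfect complexes and functors are derived. A volume form is a nowhere vanishing top form.

## 1. The Calabi–Yau fibration

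In this section we present an arbitrary equivalence as a family, and compare canonical forms on its two sides.

**1.1.** Let $P$ be the kernel of $\Phi$, and let $Z\subset X\times Y$ be its support. Both projections of $Z$ are surjective with connected fibres, and the kernel of $\Phi^{-1}$ has the same support [Hu1, §6.1]. Commutation with Serre functors gives a canonical isomorphism
$$\theta:P\otimes\mathrm{pr}_X^*\omega_X\xrightarrow{\ \sim\ }P\otimes\mathrm{pr}_Y^*\omega_Y ,$$
compatible with the Serre traces $\operatorname{Tr}:\operatorname{Hom}(\mathcal E,\mathcal E\otimes\omega[n])\to\mathbb C$.

Let $F,F'$ be smooth projective varieties of dimension $d$ over a field, with volume forms $\eta,\eta'$. We say that an equivalence $\Psi:D(F)\to D(F')$ *matches* $\eta$ with $\eta'$ if, over an algebraic closure,
$$\operatorname{Tr}(\eta\cdot u)=\operatorname{Tr}(\eta'\cdot\Psi u)\qquad\text{for all }\mathcal E\text{ and all }u\in\operatorname{Ext}^d(\mathcal E,\mathcal E).$$
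Equivalently, the isomorphism of Serre functors carries $\eta$ to $\eta'$. Signs will play no role.

**Lemma 1.2.** *Let $U,V$ be smooth and projective over a smooth affine variety $B=\operatorname{Spec}R$. Suppose that an equivalence $D(U)\to D(V)$ induces an $R$-linear map on $HH^0$. Then it is $R$-linear in a unique way. It is given by a kernel on $U\times_BV$, which induces equivalences on all fibres.*

*Proof.* An $R$-linear structure on a dg category $\mathcal C$ is a map of $E_2$-algebras from $R$ to the Hochschild cochains of $\mathcal C$ [Lur, Appendix D]. Here $HH^{<0}=0$, so the space of such maps is the discrete set of algebra maps $R\to HH^0$. This proves the first claim. The kernel exists by [Toë, Theorem 8.9], and invertible kernels are stable under base change. ∎

**Proposition 1.3.** *There are dense open sets $X^0\subset X$, $Y^0\subset Y$, a smooth affine variety $B$, and smooth projective morphisms $f:X^0\to B$, $f':Y^0\to B$ with connected fibres of dimension $d$, with the following properties.*

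1. *$\Phi$ restricts to a $B$-linear equivalence $D(X^0)\to D(Y^0)$. The sets $X_b\sqcup Y_b$ are classes of the equivalence relation on $X\sqcup Y$ generated by $Z$.*
2. *The canonical bundles of the fibres have a common finite order $r$, and $\omega_{X^0/B}^r$ is trivial.*
3. *$c_1(X)^{n-d+1}=0$, and $\pm K_X$ have Iitaka dimension at most $n-d$.*

*Proof.* Apply Campana's quotient theorem [Kol, IV.4.16] to the family of connected subsets $Z_y\subset X$. It gives a proper morphism $f:X^0\to B$ from a dense open set whose fibres are equivalence classes. Shrink $B$ so that it is smooth and affine and $f$ is smooth.

The set $Y^0=\{y:Z_y\subset X^0\}$ is open and nonempty, and $Z\cap(X^0\times Y)=Z\cap(X\times Y^0)$. Call this set $Z^0$. Then $P$ and its inverse restrict to inverse equivalences between $D(X^0)$ and $D(Y^0)$.

On $HH^0$ we obtain $\mathcal O(Y^0)\cong\mathcal O(X^0)=\mathcal O(B)$. This defines $f'$, and $f\,\mathrm{pr}_X=f'\,\mathrm{pr}_Y$ on $Z^0$. The map $f'$ is proper, because $Z^0$ is proper over $B$ and surjects onto $Y^0$. Its fibres are connected because $\mathcal O(Y^0)=\mathcal O(B)$. Shrinking again and applying Lemma 1.2 proves (1).

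The classes $c_1(X)$ and $c_1(Y)$ agree on the normalization of each component of $Z$ [Hu1, Lemma 6.9]. Let $\Gamma$ be a smooth compactification of $X^0\times_BX^0$ mapping to $X\times X$. Some smooth projective variety parametrizing chains $x_0,y_1,x_1,\dots,x_m$ of $Z$-related points surjects onto $\Gamma$ by $(x_0,x_m)$. After an alteration, each link of the chain lifts to the normalization of $Z$. Pullback under a surjection of smooth projective varieties is injective on rational cohomology. Hence
$$\mathrm{pr}_1^*c_1(X)=\mathrm{pr}_2^*c_1(X)\quad\text{on }\Gamma .$$
Restricting to $X_b\times X_b$ gives $c_1(X_b)=0$. Thus $\omega_{X_b}$ is torsion [Bea], and (2) holds after shrinking $B$.

Let $V\subset X$ be a general complete intersection of dimension $n-d$. A component of $\mathrm{pr}_2^{-1}(V)$ dominates $X$ under $\mathrm{pr}_1$, and $\mathrm{pr}_2^*c_1^{n-d+1}$ vanishes on it. This proves the first part of (3). The second part holds because ratios of sections of $\omega_X^m$ are constant on the fibres of $f$. ∎

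**1.4.** Shrink $B$ so that it has a volume form $\beta$, and use $\beta$ to identify relative and absolute canonical bundles. Relative Serre duality gives an isomorphism $\theta_B$ analogous to $\theta$, which commutes with base change.

We have $\theta_B=\theta$. Indeed, they differ by a unit in $HH^0=\mathcal O(B)$. For objects supported on one fibre, the absolute trace is the residue of the relative trace. Both isomorphisms preserve it, so the unit equals $1$ at every point.

Choose a trivialization $s$ of $\omega^r_{X^0/B}$ and regard it as an isomorphism of functors. Transport by $\Phi$ and $\theta$ gives a trivialization $s'$ of $\omega^r_{Y^0/B}$. Put $\sigma=s\beta^r$ and $\sigma'=s'\beta^r$.

**Lemma 1.5.** *On the normalization of each component of $Z$ meeting $Z^0$, the ratio $\sigma'/\sigma$ extends to a nowhere vanishing section of $\mathrm{pr}_Y^*\omega_Y^r\otimes\mathrm{pr}_X^*\omega_X^{-r}$.*

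*Proof.* Pull back a cohomology sheaf of $P$ supported generically on this component. The isomorphism $\theta^r$ acts on the pullback, and over $Z^0$ it acts as multiplication by $\sigma'/\sigma$. Taking determinants in codimension one shows that a positive power of $\sigma'/\sigma$ has neither zeros nor poles. ∎

**1.6.** Let $\tilde X$ be the space of nonzero vectors $\eta$ in $\omega_{X^0/B}$. Map it to $\tilde B=B\times\mathbb G_m$ by $(f,\eta^r/s)$. The fibre over $(b,c)$ is the connected étale cover $\eta^r=cs$ of $X_b$, and $\eta$ is a volume form on it. These fibres are the Calabi–Yau fibres of (0.4). Define $\tilde Y$ and $\eta'$ using $s'$.

A quasi-coherent complex on $\tilde X$ is a complex $\mathcal E$ on $X^0$ together with an isomorphism $\mathcal E\cong\mathcal E\otimes\omega_{X^0/B}$. So $(\Phi,\theta)$ defines an equivalence $D(\tilde X)\to D(\tilde Y)$. It intertwines $\eta^r/s$ with $\eta'^r/s'$, and is therefore $\tilde B$-linear by Lemma 1.2.

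On each fibre this equivalence matches $\eta$ with $\eta'$. Indeed, after pushforward to $X_b$ and $Y_b$ this is its definition, and finite étale pushforward preserves traces.

If the fibres of $\tilde X$ are abelian varieties or K3 surfaces, then so are those of $\tilde Y$, by invariance of the irregularity [PS]. When $d\le2$, one of these cases occurs. We count a point as an abelian variety.

## 2. Volumes and abelian fibres

Here we reduce the comparison of $X$ and $Y$ to a statement about Calabi–Yau fibres, and prove that statement in the abelian case.

**2.1.** Spread out all our data over a smooth $\mathbb Z$-algebra $\Lambda\subset\mathbb C$, which we enlarge when necessary. An *admissible field* is a finite extension $K$ of some $\mathbb Q_p$ with an injection $\Lambda\to\mathcal O_K$. We write $k_K$ for its residue field and $q_K=\#k_K$.

By Baire's theorem, every homomorphism from $\Lambda$ to a finite field $k$ lifts to an injection into $W(k)$. Also $\bar K\cong\mathbb C$ over $\Lambda$, so the conclusions of Section 1 apply to fibres over $K$-points.

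A volume form $\eta$ on a smooth $K$-variety defines a measure $|\eta|$ on its $K$-points, with the normalization $\operatorname{vol}(\mathcal O_K)=1$. Weil's measure $\mu_X$ on $X(K)$ is defined by local generators of the canonical bundle of the integral model. Its total mass is $q_K^{-n}\#X(k_K)$.

We say that $\Phi$ satisfies condition (V) if the following holds for some $\Lambda$:

> **(V)** For every admissible $K$ and every $\tilde b\in\tilde B(K)$, the spaces $\tilde X_{\tilde b}(K)$ and $\tilde Y_{\tilde b}(K)$ have equal volumes for $|\eta|$ and $|\eta'|$.

These volumes are locally constant in $\tilde b$. So it is enough to check (V) on a Zariski dense open subset of $\tilde B$.

**Proposition 2.2.** *If (V) holds, then $f_*\mu_X=f'_*\mu_Y$ on $B(K)$ for every admissible $K$, and $X$ and $Y$ have the same Hodge numbers.*

*Proof.* On $X^0(K)$ we have $\mu_X=\|\sigma\|^{-1/r}|\sigma|^{1/r}$, where the norm comes from the integral model. Lemma 1.5, spread out over $\Lambda$, gives $\|\sigma(x)\|=\|\sigma'(y)\|$ for $(x,y)\in Z^0(\bar K)$. By Proposition 1.3(1), both norms are pulled back from a single function on $B(K)$.

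It remains to compare the volumes of $X_b(K)$ and $Y_b(K)$ for $|s|^{1/r}$ and $|s'|^{1/r}$. A point $x\in X_b(K)$ lifts to the cover indexed by exactly one class $c\in K^\times/K^{\times r}$. Therefore
$$\operatorname{vol}X_b(K)=\frac1{\#\mu_r(K)}\sum_c|c|^{-1/r}\operatorname{vol}\tilde X_{(b,c)}(K),$$
and likewise for $Y$. Condition (V) now gives equality of the two measures.

Taking total masses, $X$ and $Y$ have equally many points over every finite field receiving a map from $\Lambda$. By Katz's theorem [Kat, Theorem 6.1.2], their Hodge polynomials agree. ∎

**2.3.** For a smooth projective geometrically connected $K$-variety $V$, let
$$\operatorname{ob}:\operatorname{Pic}_V(K)\to\operatorname{Br}(K)=\mathbb Q/\mathbb Z$$
be the obstruction to representing a point by a line bundle over $K$. We use Tate duality in the following form [Mil, I.3], [GWZ, §3]. *A torsor $T$ under an abelian variety has a $K$-point if and only if $\operatorname{ob}$ vanishes on $\operatorname{Pic}^0_T(K)$.*

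For a curve $C$, apply this to the Abel map $C\to\operatorname{Pic}^1_C$. It shows that $\operatorname{Pic}^1_C(K)\neq\emptyset$ if and only if $\operatorname{ob}$ vanishes on $\operatorname{Pic}^0_C(K)$.

**2.4.** We also need the top product in the Ext algebra of a subvariety. Let $V$ be smooth of dimension $m$ and codimension $c$ in a smooth projective variety with volume form $\eta$. Let $\ell$ be a line bundle on $V$. Take $a_i\in H^1(\mathcal O_V)\subset\operatorname{Ext}^1(\ell,\ell)$, and classes $b_j\in\operatorname{Ext}^1(\ell,\ell)$ with images $\nu_j$ in the sections of the normal bundle $\mathcal N$. Then
$$\operatorname{Tr}(\eta\cdot a_1\cdots a_mb_1\cdots b_c)=\pm\int_Va_1\cdots a_m\cdot\iota_{\nu_1\wedge\dots\wedge\nu_c}\eta .$$
This follows from multiplicativity of the spectral sequence $H^i(V,\wedge^j\mathcal N)\Rightarrow\operatorname{Ext}^{i+j}(\ell,\ell)$ and compatibility of the trace with the Gysin map. No degeneration is required.

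**Proposition 2.5.** *If the Calabi–Yau fibre is abelian, then (V) holds.*

*Proof.* Let $F,F'$ be corresponding fibres over $K$. They are torsors under abelian varieties $A,A'$. Conjugation of kernels induces an isomorphism
$$G=A\times\hat A\xrightarrow{\ \sim\ }G'=A'\times\hat A'$$
between the identity components of the autoequivalence groups [Or1, Rou]. It is canonical, hence defined over $K$. Its differential is the induced map on $\operatorname{Ext}^1(\mathcal O_\Delta,\mathcal O_\Delta)$.

Suppose that $F(K)\ne\emptyset$. Then every element of $G(K)$ is represented by a kernel over $K$, and so is every element of $G'(K)$. In particular $\operatorname{ob}$ vanishes on $\hat A'(K)$, so $F'(K)\ne\emptyset$ by (2.3). By symmetry, we may assume that $F=A$ and $F'=A'$.

Define a volume form $\hat\eta$ on $\hat A$ by $\hat\eta(a_1,\dots,a_d)=\int\eta\,a_1\cdots a_d$ for $a_i\in H^1(\mathcal O_A)$. By (2.4) for the diagonal, $\eta\wedge\hat\eta$ is, up to sign, the form
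$$(u_1,\dots,u_{2d})\longmapsto\operatorname{Tr}\big((\eta\boxtimes\eta)\,u_1\cdots u_{2d}\big)$$
on $\operatorname{Ext}^1(\mathcal O_\Delta,\mathcal O_\Delta)$.

Conjugation of kernels is the external product of our equivalence with its conjugate by duality. Both factors match $\eta$ with $\pm\eta'$. Hence $G\cong G'$ identifies $\eta\wedge\hat\eta$ with $\pm\eta'\wedge\hat\eta'$. It now suffices to prove that $\operatorname{vol}\hat A(K)=\operatorname{vol}A(K)$, and similarly for $A'$.

Let $\varphi:A\to\hat A$ be the polarization given by an ample line bundle of Euler characteristic $\chi$. Then $\deg\varphi=\chi^2$ and $\varphi^*\hat\eta=\pm\chi\eta$. Let $k_0,k_1$ be the orders of the kernel and cokernel of $\varphi$ on $K$-points. Then
$$\operatorname{vol}\hat A(K)=|\chi|\,(k_1/k_0)\operatorname{vol}A(K).$$
Since $\varphi$ is self-dual, Tate duality and the Kummer sequence show that $H^i(K,\ker\varphi)$ has order $k_0,k_1^2,k_0$ for $i=0,1,2$. The local Euler characteristic formula [Mil, I.2.8] gives $(k_0/k_1)^2=|\chi|^2$, as required. ∎

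Propositions 2.2 and 2.5 prove Theorem 0.5(b).

## 3. K3 fibres

In this section we show that suitable symmetric powers of derived equivalent K3 surfaces have equal volumes.

**3.1.** Let $F$ be a K3 surface with volume form $\eta$. A family of sheaves on $F$ over a smooth base defines Mukai's two-form
$$\tau(a,b)=\operatorname{Tr}(\eta\cdot ab),$$
evaluated on Kodaira–Spencer classes. We use the following facts [Muk], [HL, Chapter 10]. The form is a component of the second Chern character of the family. It is therefore defined for perfect complexes and is additive in exact sequences. The space of simple sheaves with Mukai vector $v$ is smooth of dimension $v^2+2$, and $\tau$ is symplectic on it.

Let $\mathcal L$ be base point free with $\mathcal L^2=2g-2>0$, so that $\dim|\mathcal L|=g$. Write $\operatorname{Pic}^m(\mathcal L)$ for the relative Picard variety in degree $m$ of the smooth curves in $|\mathcal L|$. The corresponding stack $\mathcal Pic^m(\mathcal L)$ is a $\mathbb G_m$-gerbe over it.

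**Lemma 3.2.** *Work over an algebraically closed field of characteristic zero. In every component of the space of simple pure one-dimensional sheaves with determinant $\mathcal L$, the general member is a line bundle on a smooth curve.*

*Proof.* The component has dimension $2g$ and maps to $|\mathcal L|$ by Fitting support. It suffices to show that the fibres are isotropic. They then have dimension at most $g$, so the map is dominant.

Consider a family supported on a fixed curve $C$. After shrinking its base, dévissage writes its class in K-theory as a combination of families pushed forward from the normalization of $C_{\rm red}$. For such a family the Yoneda product factors through an $\operatorname{Ext}^2$ group on a smooth curve, which is zero. Additivity gives $\tau=0$. ∎

**Proposition 3.3.** *Let $k$ be a field with $\bar k\cong\mathbb C$. Suppose that an equivalence of K3 surfaces $F,F'$ over $k$ matches $\eta$ with $\eta'$. Then there are base point free line bundles $\mathcal L,\mathcal L'$ of the same square $2g-2>0$, and a $k$-isomorphism between dense open substacks of*
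$$\mathcal Pic^m(\mathcal L)\quad\text{and}\quad\mathcal Pic^{m'}(\mathcal L')$$
*for some $m,m'$. It is the identity on $\mathbb G_m$ and preserves $\tau$ up to sign. We may take $g-1$ divisible by any prescribed positive integer.*

*Proof. Step 1.* We first replace the equivalence by one whose kernel is a family of stable sheaves. We use the fact that matching agrees with the action of the cohomological transform on $H^{2,0}$ [Căl, MS].

Let $v=(v_0,v_1,v_2)$ be the Mukai vector on $F$ corresponding to a point of $F'$. Composing with line bundle twists, the spherical twist by $\mathcal O_F$, and shifts, we may assume that $v_0>0$. These operations preserve $\eta$ up to sign.

Let $W\in D(F)$ correspond to $\mathcal O_{F'}$. Then $\chi(W,v)=1$, so $\gcd(v_0,v_1\cdot c_1(W),v_2)=1$. Put $H=\det W\otimes H_0^{jv_0}$ with $H_0$ ample and $j\gg0$. Then $H$ is ample and $\gcd(v_0,v_1\cdot H,v_2)=1$. Hence every Gieseker semistable sheaf of class $v$ is geometrically stable.

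The moduli space $F''$ of these sheaves is a K3 surface over $k$. It has a universal sheaf $\mathcal U$ over $k$, because $\det R\!\operatorname{Hom}(W,-)$ has weight one. This sheaf defines an equivalence $D(F'')\to D(F)$; see [Hu2, Chapters 10 and 16] and [LO1].

The composite $D(F'')\to D(F')$ preserves the class of a point. It therefore induces a Hodge isometry $\xi$ on $H^2$, whose $\ell$-adic completion is Galois equivariant. There is a unique element $u$ in the group generated by $-1$ and the $(-2)$-reflections of $F'_{\bar k}$ such that $u\xi$ preserves ample cones. By uniqueness, $u$ commutes with the Galois action.

By the Torelli theorem, $u\xi$ comes from a unique isomorphism $F''_{\bar k}\cong F'_{\bar k}$. Automorphisms of a K3 surface act faithfully on cohomology, so this isomorphism descends to $k$. Since $u=\pm1$ on $H^{2,0}$, we may identify $F''$ with $F'$. The equivalence defined by $\mathcal U$ then matches $\eta'$ with $\pm\eta$.

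*Step 2.* Let $\Psi:D(F)\to D(F')$ be the inverse of this equivalence, shifted so that the fibre of $\Psi(\mathcal E)$ at $y$ is $R\!\operatorname{Hom}(\mathcal U_y,\mathcal E)[1]$. For the moment we work over $\bar k$.

Suppose that $\mathcal E$ is pure of dimension one and that $R\!\operatorname{Hom}(\mathcal U_y,\mathcal E)=0$ for some $y$. All the groups $\operatorname{Ext}^2(\mathcal U_z,\mathcal E)$ vanish, since the $\mathcal U_z$ are torsion free. So $\Psi(\mathcal E)$ is locally the cokernel of an injective map between vector bundles of equal rank. It is a pure one-dimensional sheaf whose support avoids $y$.

Such an $\mathcal E$ exists for every $y$. By the Mehta–Ramanathan theorem, $\mathcal U_y$ restricts to a semistable bundle on a general curve $C\in|jH|$ for $j\gg0$. By Faltings' criterion [Fa2, Theorem I.2], there is a nonzero bundle $\mathcal E$ on $C$ with $R\!\operatorname{Hom}_C(\mathcal U_y|_C,\mathcal E)=0$.

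The Mukai vectors of all these sheaves lie on one ray, because they are orthogonal to $v$. Thus there is a Galois invariant rational class $H'$ with $H'^2=H^2$ such that $c_1(\mathcal E)=tH$ implies $c_1(\Psi\mathcal E)=tH'$. For every $y$, a positive multiple of $H'$ is represented by an effective divisor avoiding $y$. So $H'$ is nef.

*Step 3.* Fix $y,C,\mathcal E$. Replace $\mathcal E$ by a direct sum of sufficiently divisibly many copies, and deform it to a stable bundle on $C$. This preserves the vanishing at $y$.

We can thereby arrange that $\mathcal L=\det\mathcal E$ and $\mathcal L'=\det\Psi\mathcal E$ are squares of nef and big line bundles defined over $k$. Such squares are base point free [Hu2, Chapter 2]. We can also arrange the prescribed divisibility of $g-1$.

The functor $\Psi$ identifies a neighbourhood of $\mathcal E$ in the stack of simple pure sheaves with a neighbourhood of $\Psi\mathcal E$. By Lemma 3.2, general members on both sides are line bundles on smooth curves. So the locus in $\mathcal Pic^m(\mathcal L)$ which $\Psi$ sends to $\mathcal Pic^{m'}(\mathcal L')$ is open and nonempty. It is defined over $k$, and $\Psi$ preserves $\tau$ up to sign. ∎

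**3.4.** Now let $F$ be defined over a $p$-adic field $K$. Let $h_g(F/K)$ be the volume of the $K$-points of the variety of unordered $g$-tuples of distinct points of $F$, for the form $\bigwedge_i\mathrm{pr}_i^*\eta$.

**Proposition 3.5.** *If $g$ is odd, then for every $m$*
$$\int_{\operatorname{Pic}^m(\mathcal L)(K)}\exp(2\pi i\operatorname{ob})\,\big|\tau^g/g!\big|=h_g(F/K).$$

*Proof.* The integral converges absolutely. Indeed, a family of sheaves on a generically finite cover extends to a perfect complex over a smooth compactification of that cover. Hence $\tau$ is regular on a smooth compactification of $\operatorname{Pic}^m(\mathcal L)$.

The fibres over $|\mathcal L|$ are isotropic. By (2.4), at a line bundle on $C$ the form $\tau$ pairs $a\in H^1(\mathcal O_C)$ with a normal vector field $\nu$ by $\pm\int_Ca\cdot\iota_\nu\eta$. This does not depend on the line bundle or on its degree. So the measure is a measure on the base times Haar measures of the Jacobians, and both are independent of $m$.

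We claim that the integral over $\operatorname{Pic}^m_C(K)$ is independent of $m$. If $\operatorname{Pic}^1_C(K)=\emptyset$, then $\operatorname{ob}$ is nontrivial on $\operatorname{Pic}^0_C(K)$ by (2.3), and all these integrals vanish.

Otherwise $\operatorname{ob}=\alpha\cdot\deg$ for some $\alpha\in\mathbb Q/\mathbb Z$. In degree $g$ the Euler characteristic is $1$, so the determinant of cohomology trivializes the gerbe. This gives $g\alpha=0$. The canonical bundle gives $(2g-2)\alpha=0$. Since $g$ is odd, $\alpha=0$, and each integral equals $\operatorname{vol}\operatorname{Pic}^0_C(K)$. This proves the claim.

We may therefore take $m=g$, where $\operatorname{ob}=0$. A general $g$-tuple $\zeta$ lies on a unique curve $C\in|\mathcal L|$, and $\zeta\mapsto\mathcal O_C(\zeta)$ is birational. The class of $\mathcal O_C$ in K-theory is constant. By additivity, $\tau$ pulls back to the form defined by the sheaves $\mathcal O_\zeta$, namely $\pm\sum_i\mathrm{pr}_i^*\eta$. ∎

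**Corollary 3.6.** *Suppose that the Calabi–Yau fibre is a K3 surface. There is a $g>1$, with $g-1$ divisible by any prescribed positive integer, such that*
$$h_g(\tilde X_{\tilde b}/K)=h_g(\tilde Y_{\tilde b}/K)$$
*for all admissible $K$ and all $K$-points $\tilde b$ of a fixed dense open subset of $\tilde B$.*

*Proof.* Apply Proposition 3.3 over $\mathbb C(\tilde B)$, with $g$ odd, and spread out the result. The isomorphism of gerbes identifies the two integrands in Proposition 3.5. ∎

## 4. From tuples to points

We now recover the volume of a K3 fibre from that of its symmetric power. This requires estimates over field extensions, which come from toroidal models.

**4.1.** By [ADK, Theorem 1.1], a dominant morphism of complex projective varieties is birational to a toroidal morphism $\pi:\bar{\mathcal F}\to\bar S$. Here both varieties are smooth and projective, with strict normal crossings boundaries $\sum\Delta_i$ and $\sum D_j$. The boundary of $\bar{\mathcal F}$ may be chosen to contain the preimage of any given proper closed subset, and its complement embeds in the original source. The morphism $\pi$ is logarithmically smooth, and remains so after spreading out.

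Write $\pi^*D_j=\sum m_{ji}\Delta_i$ and $M=(m_{ji})$. The components $\Delta_i$ whose column in $M$ is zero dominate $\bar S$; we call them horizontal. For a set of indices $I$, let $\tilde\Delta_I$ be the $\mathbb G_m^I$-torsor of nonzero normal vectors over the corresponding open stratum. Define $\tilde D_J$ similarly.

Let $\mathcal O$ be a discrete valuation ring with uniformizer $\varpi$. An $\mathcal O$-point generically outside the boundary has a vector $x=(x_i)$ of contact orders. It also has a leading coefficient in $\tilde\Delta_I$, where $I=I(x)$ is the support of $x$. Its image has contact vector $a=Mx$. The leading coefficient of the image is given by a morphism $\pi_I:\tilde\Delta_I\to\tilde D_J$, which is equivariant for the tori and independent of $x$.

The points with contact vector $x$ are the $\mathcal O$-points of a smooth $\mathcal O$-scheme $\mathcal F_x$. It is obtained locally by substituting $\varpi^{x_i}u_i$, with $u_i$ invertible, for the equation of $\Delta_i$. Its special fibre is $\tilde\Delta_I$, and its cotangent bundle is the pullback of the logarithmic cotangent bundle. Consequently the map $\mathcal F_x\to S_a$ to the analogous scheme for $\bar S$ is smooth, with special fibre $\pi_I$.

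**Lemma 4.2.** *Let $\mathcal F\to S$ be a smooth projective family of connected surfaces with a relative volume form. After shrinking $S$ and enlarging $\Lambda$, there is an integer $N\ge1$ with the following property. Let $K$ be admissible and $b\in S(K)$. For finite $L/K$ put $V(L)=\operatorname{vol}\mathcal F_b(L)$, and let $L_t/L$ be unramified of degree $t$. Then there are $\kappa\in\mathbb Q$ and $\nu_e\in\mathbb Z\cup\{-\infty\}$ such that:*

1. *$\nu_e\le\kappa e$, with equality when $N\mid e$.*
2. *Uniformly over $L/K$ of a fixed ramification index $e$,*
$$V(L)=\big(\gamma(L)+O(q_L^{-1/2})\big)\,q_L^{\nu_e},$$
*where $\gamma(L)$ is a bounded nonnegative integer.*
3. *For fixed $L$, the number $\gamma(L_t)$ depends only on $\gcd(t,N)$. If $\nu_e$ is finite, then $\gamma(L_N)>0$.*

*Proof.* Take a toroidal model as in (4.1). Shrink $S$ so that it avoids the boundary and no fibre is contained in the boundary.

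The volume form is a rational section of the relative logarithmic canonical bundle, with divisor $\sum w_i\Delta_i$. For horizontal $\Delta_i$ we have $w_i\ge1$, since the form is regular on the general fibre. Put $w(x)=\sum w_ix_i$.

Let $a$ be the contact vector of $b$ over $K$, and let $b_L$ be its leading coefficient over $L$. Counting residue discs in the fibres of $\mathcal F_x\to S_{ea}$ gives
$$V(L)=\sum_{Mx=ea}\#\pi_{I(x)}^{-1}(b_L)(k_L)\;q_L^{-2-w(x)}.$$

Let $\Pi$ be the set of real $x\ge0$ such that $Mx=a$ and the scheme $\pi_{I(x)}^{-1}(b_K)$ is nonempty. Changing the field or the uniformizer moves $b_K$ along the one-parameter subgroup $a$. By equivariance this does not change $\Pi$.

The set $\Pi$ is closed. Indeed, contact orders define a continuous map from the compact Berkovich space of $\bar{\mathcal F}_b$ to a product of copies of $[0,\infty]$. The finite part of the image lies in $\Pi$, by taking leading coefficients. It contains the rational points of $\Pi$, by (4.1) and Hensel's lemma. These points are dense in $\Pi$, so the finite part of the image equals $\Pi$.

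Thus $\Pi$ is a finite union of closed polyhedra. Only horizontal coordinates are unbounded on it, so $w$ attains its minimum $-\kappa$ at a vertex. The denominators of a vertex divide a nonzero minor of $M$.

Let $-\nu_e$ be the minimum of $w$ on the integral points of $e\Pi$. Choose $N$ divisible by all nonzero minors of $M$. Choose it also divisible by $c!$, where $c$ bounds the number of geometric components of the fibres of all $\pi_I$. Then (1) holds.

The fibres of the $\pi_I$ are smooth surfaces in a bounded family. The Lang–Weil estimates give (2), where $\gamma(L)$ counts Frobenius-fixed geometric components over the minimizing integral points. Frobenius permutes these components with order dividing $N$, which gives (3). ∎

**4.3.** A rational $g$-tuple of distinct points over a $p$-adic field $E$ is a point with values in an étale $E$-algebra of degree $g$. Under Weil restriction, each of the two coordinates on a surface contributes the square root of the discriminant to the measure. Hence
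$$\sum_gh_g(F/E)z^g=\exp T(z),\qquad T(z)=\sum_{L/E}m(L)V(L)z^{[L:E]}.$$
The second sum runs over isomorphism classes of finite field extensions, and $m(L)=|\operatorname{disc}(L/E)|_E/\#\operatorname{Aut}(L/E)$. This is the mass formula computation used in [WY].

If $L/E$ is tame, with ramification index $j$ and residue degree $t$, then $m(L)=q_E^{t(1-j)}/\#\operatorname{Aut}(L/E)$.

**Proposition 4.4.** *Let $V,V'$ be the volume functions of two surfaces over $K$, both satisfying Lemma 4.2 with the integer $N$. Suppose that $1<g<p$, that $N\cdot N!$ divides $g-1$, and that $h_g=h_g'$ over every finite extension of $K$. Then $V(K)=V'(K)$.*

*Proof.* Replace $\kappa$ and each $\nu_e$ by the larger of the two values. Where the exponent for one surface is smaller, replace its $\gamma$ by zero. Put $\delta=V-V'$ and
$$\lambda_e=\limsup\ \log_{q_L}|\delta(L)|,$$
taken over extensions $L/K$ of ramification index $e$ as $q_L\to\infty$. Then $\lambda_e\le\nu_e\le\kappa e$.

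Weak Néron models and the trace formula write $\delta(K_t)$ as a finite sum $\sum n_i\alpha_i^t$. If $\lambda_1=-\infty$, such a sum vanishes identically and we are done. Suppose then that $\lambda_1>-\infty$.

Choose $e$ such that $\lambda_e-\kappa e$ is within less than $1/N$ of its supremum over all indices. Set
$$\rho=\max_{j\ge1}\frac{1+\nu_{ej}}j,\qquad u_j=1+\lambda_{ej}-j\rho\le0 .$$
By Lemma 4.2(1), we have $\rho\ge\kappa e+1/N$, and the maximum is attained at some $j_0\le N$. For $j\ge2$,
$$u_j-u_1=(\lambda_{ej}-\kappa ej)-(\lambda_e-\kappa e)-(j-1)(\rho-\kappa e)<0 .$$

Let $E/K$ have ramification index $e$, and let $q=q_E$ be large. With $T,T'$ as in (4.3), write
$$\exp T-\exp T'=(T-T')\sum_iG_iz^i,\qquad \sum_iG_iz^i=\int_0^1\exp\big(yT+(1-y)T'\big)\,dy .$$
The $G_i$ are nonnegative, and the hypothesis becomes
$$\sum_{[L:E]\le g}m(L)\,\delta(L)\,G_{g-[L:E]}=0. \tag{$*$}$$
All extensions occurring here are tame, and their number is bounded.

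By the definition of $\rho$, we have $G_i=O(q^{i(\rho-1)})$ for $i\le g$. For $i=g-1$ there is a lower bound of the same order. To see this, use only the field $E_N(\varpi_E^{1/j_0})$. Its degree $Nj_0$ divides $g-1$, and Lemma 4.2(3) applies to it.

Divide $(*)$ by $q^{g(\rho-1)}$. A term with ramification index $j$ and residue degree $t$ is then $O(q^{tu_j+\varepsilon})$ for every $\varepsilon>0$. The term $L=E$ is comparable to $\delta(E)q^{1-\rho}$. Along a suitable sequence of fields $E$, its absolute value is at least $q^{u_1-\varepsilon}$.

If $u_1<0$, then $tu_j<u_1$ for every $(j,t)\neq(1,1)$. The term $L=E$ cannot be cancelled, a contradiction.

If $u_1=0$, then $\lambda_e=\nu_e=\rho-1$. So $(\gamma-\gamma')(E)\ne0$ for some $E$. Replace $E$ by $E_{t_0}$, where $t_0$ is the largest divisor of $N$ for which this difference is still nonzero. By Lemma 4.2(3), each $(\gamma-\gamma')(E_t)$ is now either zero or equal to $(\gamma-\gamma')(E)$.

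Apply $(*)$ to the fields $E_t$ with $t\equiv1\bmod N$ and $t\to\infty$. The ramified terms tend to zero, because $u_j<0$ for $j\ge2$. Up to $o(1)$, the unramified terms all have the same sign, and the first is bounded away from zero. This is again a contradiction. ∎

**Corollary 4.5.** *If $d\le2$, then (V) holds.*

*Proof.* The abelian case is Proposition 2.5. For K3 fibres, choose one $N$ in Lemma 4.2 for both $\tilde X\to\tilde B$ and $\tilde Y\to\tilde B$. Choose $g$ by Corollary 3.6, with $N\cdot N!$ dividing $g-1$. Invert the primes up to $g$ in $\Lambda$, and apply Proposition 4.4. ∎

## 5. The Hodge structures

It is not known in general that point counts determine rational Hodge structures. In this section we apply the equality of measures one stratum at a time. Only curves and surfaces then occur, and for those the implication is available.

**5.1.** Let $\chi_H$ be the compactly supported Euler characteristic with values in the Grothendieck ring of polarizable rational Hodge structures. Let $\mathbb L$ be the class of the affine line.

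**Lemma 5.2.** *Let $\mathcal W$ be a $\mathbb Z[\mathbb L]$-linear combination of varieties over a complex variety $S$. Suppose that their fibres have dimension at most two, and that all two-dimensional components have Kodaira dimension at most zero. Suppose that, for a model over $\Lambda$, the point count of the fibre of $\mathcal W$ vanishes at every point of $S$ over a finite field. Then $\chi_H(\mathcal W)=0$.*

*Proof.* By noetherian induction we may take $S$ smooth and irreducible, and shrink it freely. Resolving generic fibres, we may assume that all the families are smooth and projective.

In each weight, collect the higher direct images with their Tate twists according to sign. This gives two variations of Hodge structure $\mathbb V^+$ and $\mathbb V^-$. It suffices to prove that they are isomorphic.

Let $V^\pm$ be their fibres at a complex point lying over the generic point of the model of $S$. The Galois group of the function field of the model acts on $V^\pm\otimes\mathbb Q_\ell$. By the Weil conjectures and Chebotarev's theorem, these two representations have the same semisimplification.

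We claim that they are semisimple, and that equivariant maps between them lie in $\operatorname{Hom}_{\rm Hodge}(V^+,V^-)\otimes\mathbb Q_\ell$. This may be checked after a finite field extension and a Tate twist.

In odd weight, $V^\pm$ are first cohomology groups of abelian varieties, and the claim is Faltings' theorem [Fa1, FW]. In even weight, the classification of surfaces shows that they are sums of Tate structures and summands of $H^2$ of abelian or K3 surfaces. These are abelian motives satisfying the Mumford–Tate conjecture [And]. Their direct sum satisfies it too, by Commelin's theorem [Com], and the claim follows.

Equivariant maps are in particular invariant under geometric monodromy. So the rational vector space of monodromy invariant Hodge morphisms $V^+\to V^-$ contains an isomorphism after tensoring with $\mathbb Q_\ell$. It therefore contains a rational isomorphism. By the theorem of the fixed part, this extends to an isomorphism of variations. ∎

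**5.3.** *Proof of Theorem 0.5(a).* Choose toroidal models $\bar X\to\bar B$ and $\bar Y\to\bar B$ of $f$ and $f'$, with birational morphisms $\bar X\to X$ and $\bar Y\to Y$. To obtain a common base, first treat $X$, then treat $Y$ over the resulting base. Pull back the first model as a saturated logarithmic scheme and resolve it torically.

Write $K_{\bar X/X}=\sum(A_i-1)\Delta_i$, so that $A_i\ge1$, and put $A(x)=\sum A_ix_i$. The change of variables formula of motivic integration [DL] gives
$$\chi_H(X)=\sum_a\chi_H(\mathcal V_a),\qquad \mathcal V_a=\sum_{Mx=a}[\tilde\Delta_{I(x)}]\,\mathbb L^{-A(x)},$$
in the ring completed with respect to decreasing weight. Define $\mathcal V'_a$ in the same way for $Y$. Both are classes over $\tilde D_J$, where $J$ is the support of $a$.

Let $\bar b\in\tilde D_J(k_K)$. The point count of the fibre of $\mathcal V_a$ at $\bar b$ is $q_K^n$ times the $f_*\mu_X$-measure of the set of points with contact vector $a$ and leading coefficient $\bar b$. By Proposition 2.2 and Corollary 4.5, the fibre of $\mathcal V'_a$ has the same count.

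Multiply $\mathcal V_a-\mathcal V_a'$ by the factors $\mathbb L^{A_i}-1$ for the horizontal components on both sides, and by a power of $\mathbb L$. The result $\mathcal W_a$ is a finite $\mathbb Z[\mathbb L]$-linear combination of varieties over $\tilde D_J$, and its fibrewise point count is zero.

The fibres of these varieties have dimension $d\le2$. Suppose that $d=2$, and take a general algebraic arc in $\bar B$ with contact vector $a$ and prescribed leading coefficient. By (4.1), the corresponding fibre of $\pi_I$ is the special fibre of a smooth model of an open subset of the surface over this arc. Its components are thus birational to components of a degeneration of surfaces with torsion canonical bundle. Plurigenera of such components are at most those of the general fibre [Tak, Theorem 1.2]. So they have Kodaira dimension at most zero.

Lemma 5.2 gives $\chi_H(\mathcal W_a)=0$. The factors introduced above are invertible in the completed ring, so $\chi_H(\mathcal V_a)=\chi_H(\mathcal V'_a)$. Summing over $a$ gives $\chi_H(X)=\chi_H(Y)$.

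Finally, $H^i$ is pure of weight $i$, and polarizable Hodge structures are semisimple. Hence $H^i(X,\mathbb Q)\cong H^i(Y,\mathbb Q)$ for every $i$. ∎

Theorem 0.3 now follows from Proposition 1.3(3).

**5.4.** Proposition 2.2 makes no assumption on $d$. The obstacle to going further is therefore a question about Calabi–Yau varieties over local fields, and we expect it to have a positive answer.

**Conjecture 5.5.** *Every derived equivalence of smooth complex projective varieties satisfies condition (V).*

By Proposition 2.2 this would imply the derived invariance of all Hodge numbers. The first case which our methods leave open is that of non-abelian Calabi–Yau fibres of dimension three.

## References

- [Ab1] R. Abuaf, *Hirzebruch signature theorem on Hochschild homology, with applications to derived invariance of Hodge numbers*, arXiv:2609.08917.
- [Ab2] R. Abuaf, *Derived invariance of holomorphic two-forms and homological motives of stably holomorphically symplectic varieties*, arXiv:2611.11708.
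- [AC] D. Arinkin, A. Căldăraru, *When is the self-intersection of a subvariety a fibration?*, Adv. Math. 231 (2012).
- [ADK] D. Abramovich, J. Denef, K. Karu, *Weak toroidalization over non-closed fields*, arXiv:1010.6171.
- [And] Y. André, *On the Shafarevich and Tate conjectures for hyperkähler varieties*, Math. Ann. 305 (1996).
- [Ant] B. Antieau, *Hodge numbers are derived invariants for complex fourfolds*, antieau.github.io, 31 July 2026.
- [Bat] V. Batyrev, *Birational Calabi–Yau n-folds have equal Betti numbers*, in New Trends in Algebraic Geometry, 1999.
- [Bea] A. Beauville, *Variétés kählériennes dont la première classe de Chern est nulle*, J. Differential Geom. 18 (1983).
- [Căl] A. Căldăraru, *The Mukai pairing, I: the Hochschild structure*, arXiv:math/0308079.
- [Com] J. Commelin, *The Mumford–Tate conjecture for products of abelian varieties*, arXiv:1804.06840.
- [COW] F. Carocci, G. Orecchia, D. Wyss, *BPS invariants from p-adic integrals*, Compositio Math. 160 (2024).
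- [CP] F. Caucci, G. Pareschi, *Derived invariants arising from the Albanese map*, arXiv:1807.09854.
- [Den] J. Denef, *Geometric proofs of theorems of Ax–Kochen and Eršov*, Amer. J. Math. 138 (2016).
- [DL] J. Denef, F. Loeser, *Germs of arcs on singular algebraic varieties and motivic integration*, Invent. Math. 135 (1999).
- [Fa1] G. Faltings, *Endlichkeitssätze für abelsche Varietäten über Zahlkörpern*, Invent. Math. 73 (1983).
- [Fa2] G. Faltings, *Stable G-bundles and projective connections*, J. Algebraic Geom. 2 (1993).
- [FW] G. Faltings, G. Wüstholz et al., *Rational Points*, Vieweg, 1984, Chapter VI.
- [GWZ] M. Groechenig, D. Wyss, P. Ziegler, *Mirror symmetry for moduli spaces of Higgs bundles via p-adic integration*, Invent. Math. 221 (2020).
- [HL] D. Huybrechts, M. Lehn, *The Geometry of Moduli Spaces of Sheaves*, 2nd ed., Cambridge, 2010.
- [HT] B. Hassett, Y. Tschinkel, *Rational points on K3 surfaces and derived equivalence*, arXiv:1411.6259.
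- [Hu1] D. Huybrechts, *Fourier–Mukai Transforms in Algebraic Geometry*, Oxford, 2006.
- [Hu2] D. Huybrechts, *Lectures on K3 Surfaces*, Cambridge, 2016.
- [Ito] T. Ito, *Stringy Hodge numbers and p-adic Hodge theory*, Compositio Math. 140 (2004).
- [Kat] N. Katz, appendix to T. Hausel, F. Rodriguez-Villegas, *Mixed Hodge polynomials of character varieties*, Invent. Math. 174 (2008).
- [Kaw] Y. Kawamata, *D-equivalence and K-equivalence*, J. Differential Geom. 61 (2002).
- [Kol] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.
- [LO1] M. Lieblich, M. Olsson, *Fourier–Mukai partners of K3 surfaces in positive characteristic*, arXiv:1112.5114.
- [LO2] M. Lieblich, M. Olsson, *Derived equivalences over base schemes and support of complexes*, arXiv:2208.14378.
- [Lur] J. Lurie, *Spectral Algebraic Geometry*, 2018.
- [Mil] J. Milne, *Arithmetic Duality Theorems*, 2nd ed., 2006.
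- [MS] E. Macrì, P. Stellari, *Infinitesimal derived Torelli theorem for K3 surfaces*, IMRN (2009).
- [Muk] S. Mukai, *Symplectic structure of the moduli space of sheaves on an abelian or K3 surface*, Invent. Math. 77 (1984).
- [Or1] D. Orlov, *Derived categories of coherent sheaves on abelian varieties and equivalences between them*, Izv. Math. 66 (2002).
- [Or2] D. Orlov, *Derived categories of coherent sheaves and motives*, Russian Math. Surveys 60 (2005).
- [PoS] B. Poonen, M. Stoll, *The Cassels–Tate pairing on polarized abelian varieties*, Ann. of Math. 150 (1999).
- [PS] M. Popa, C. Schnell, *Derived invariance of the number of holomorphic 1-forms and vector fields*, Ann. Sci. ÉNS 44 (2011).
- [Rou] R. Rouquier, *Automorphismes, graduations et catégories triangulées*, J. Inst. Math. Jussieu 10 (2011).
- [Tae] L. Taelman, *Derived equivalences of hyperkähler varieties*, Geom. Topol. 27 (2023).
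- [Tak] S. Takayama, *On the invariance and lower semi-continuity of plurigenera of algebraic varieties*, J. Algebraic Geom. 16 (2007).
- [Tod] Y. Toda, *Fourier–Mukai transforms and canonical divisors*, Compositio Math. 142 (2006).
- [Toë] B. Toën, *The homotopy theory of dg-categories and derived Morita theory*, Invent. Math. 167 (2007).
- [WY] M. M. Wood, T. Yasuda, *Mass formulas for local Galois representations and quotient singularities I*, IMRN (2015).
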